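\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inn}[2]{\langle #1,#2\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Maximal functions associated to degenerate submanifolds]{Sharp $L^p$ estimates for maximal functions associated to degenerate submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the maximal function generated by the dilates of a smooth measure on an arbitrary smooth submanifold of $\R^d$. For $d\le 5$ we prove the conjecture of Stein and Iosevich--Sawyer that Fourier decay of order $1/q$, with $q\ge2$, implies $L^p$ boundedness for $p>q$. There is no assumption on codimension, convexity, analyticity or position relative to the origin. In every dimension we determine the critical exponent of a submanifold of finite type whenever this exponent exceeds $\max\{2,\lfloor d/2\rfloor\}$. The proof rests on a Nikodym maximal estimate, obtained from an induction scheme that uses no resolution of singularities.
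\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

Let $d,k\ge1$, let $\Phi\colon\R^k\to\R^d$ be a $C^\infty$ map and let $\rho\in C_c^\infty(\R^k)$ be non-negative. Write $\mu$ for the image of $\rho(u)\,du$ under $\Phi$. Every smooth, non-negative, compactly supported density on a $k$-dimensional submanifold of $\R^d$ has this form. We are interested in the operators
\[
\cA_tf(x):=\int f(x-ty)\,d\mu(y),\qquad \cM f(x):=\sup_{t>0}|\cA_tf(x)|,
\]
and in how their mapping properties depend on the decay estimate
\begin{equation}\label{eq: decay}
|\widehat\mu(\xi)|\le C|\xi|^{-1/q}\qquad\text{for all }\xi\in\R^d\setminus\{0\}.
\end{equation}
When $q<2$, Plancherel's theorem and a Sobolev embedding show that $\cM$ is bounded on $L^2$ (see \cite{Stein76,Greenleaf}). This argument breaks down for $q\ge2$. For hypersurfaces, it was conjectured by Stein when $q=2$, and by Iosevich--Sawyer \cite{IS} when $q>2$, that \eqref{eq: decay} nevertheless implies boundedness on $L^p$ for all $p>q$. Our first result proves this conjecture in dimensions up to five, and in any codimension.

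\begin{theorem}\label{thm: decay}
Let $d\le5$ and $q\ge2$. If \eqref{eq: decay} holds, then $\cM$ is bounded on $L^p(\R^d)$ for all $p>q$. The same is true for $d\ge6$ provided $q\ge\lfloor d/2\rfloor$.
\end{theorem}

We deduce this from a statement that is sharp for each individual measure. Let $h(\mu)$ be the infimum of those $q>0$ for which there is a constant $C$ such that
\begin{equation}\label{eq: slab}
\mu\{y:|\inn{\xi}{y}-1|\le\delta\}\le C\delta^{1/q}\qquad\text{for all }\xi\in\R^d\text{ and }\delta>0.
\end{equation}

\begin{theorem}\label{thm: main}
Suppose that $|\widehat\mu(\xi)|\le C|\xi|^{-\eps_0}$ for some $\eps_0>0$. Then $\cM$ is bounded on $L^p(\R^d)$ for
\[
p>\max\{2,\ \lfloor d/2\rfloor,\ h(\mu)\},
\]
and it is unbounded for $1\le p<h(\mu)$.
\end{theorem}

The hypothesis holds for all submanifolds of finite type \cite[Chapter VIII]{SteinBook}, and it can be dropped when $\Phi$ is analytic (see \S\ref{sec: further}). Thus, for $d\le5$ and $p>2$, concentration near hyperplanes is the only obstruction to boundedness, up to the endpoint. We do not settle the case $p=h(\mu)$, nor the range $2<p\le\lfloor d/2\rfloor$ for $d\ge6$.

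In the plane, the conjecture is a consequence of the work of Bourgain \cite{Bourgain} and Iosevich \cite{Iosevich}. Convex hypersurfaces of finite line type were treated in \cite{IS}. Ikromov--Kempe--M\"uller \cite{IKM} proved the conjecture for surfaces in $\R^3$ whose tangent planes avoid the origin. They also expressed the critical exponent through Newton polygons, which we do not attempt. S.~Oh \cite{Oh} settled the case $q=2$ for hypersurfaces in all dimensions. In $\R^4$ there are results for a class of hypersurfaces with vanishing Gaussian curvature \cite{IT} and for certain surfaces of codimension two \cite{HK}. To our knowledge, Theorem~\ref{thm: decay} is new for every $d\ge4$.

A non-degenerate curve in $\R^d$ satisfies \eqref{eq: decay} with $q=d$. In this case Theorem~\ref{thm: decay} is the helical maximal theorem, which is due to Beltran--Guo--Hickman--Seeger \cite{BGHS} and Ko--Lee--Oh \cite{KLO} for $d=3$, to Gan--Maldague--Oh \cite{GMO} for $d=4$, and to Gan--Oh--Shin \cite{GOS} in general. Our argument does not use these results. Its one deep input is decoupling for the moment curve \cite{BDG}.

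The approach of \cite{BGHS} pairs a square function estimate with an $L^2$ Nikodym estimate, and Govindan Sheri \cite{GS} extended the latter to all dimensions by an induction on the order of contact. We use a different Nikodym operator, in which the input may depend on the point of the submanifold, and we estimate it on $L^{q+1}$. Orthogonality then lowers the exponent from $q+1$ to $q$. The Nikodym estimate follows from a weighted decoupling inequality whose weight is again a Nikodym average, so that the operator norm is bounded by a power of itself smaller than one. This inequality is a form of the refined decoupling of \cite{GIOW}. The idea of combining refined decoupling with Kakeya-type estimates in this problem appears in \cite{GOS}.

The main new ingredient is the decomposition behind the weighted inequality. We rescale repeatedly within a compact class of analytic maps, in the spirit of Yomdin \cite{Yomdin}. Each step only requires a description of the generic points of a submanifold. There, a count of dimensions shows that the hyperplanes of high order of contact are organised by a single parameter. This count is the source of the number $\lfloor d/2\rfloor$.

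\subsection*{Outline of the paper}
\begin{itemize}
\item In \S\ref{sec: reductions} the positive results are reduced to a frequency localised estimate, Proposition~\ref{prop: main}.
\item In \S\ref{sec: main} that estimate is derived from a single inductive step, Proposition~\ref{prop: step}.
\item In \S\ref{sec: step} the inductive step is proved.
\item In \S\ref{sec: sharpness} we prove the negative part of Theorem~\ref{thm: main}.
\item In \S\ref{sec: further} we record two extensions and the limits of the method.
\end{itemize}

\section{Notational conventions}\label{sec: notation}

We write $Q:=[-1,1]^k$ and $\D:=\{v\in\mathbb C^k:|v_i|<2\text{ for all }i\}$. A holomorphic map is \emph{real} if it takes real values at real points. The closed unit ball of $\R^{d+1}$ is $\mathbb B$. A \emph{form} is a real homogeneous polynomial, and a \emph{pure power} is a multiple of a power of a linear form. The \emph{leading form} of a function at a point is the first non-zero homogeneous term of its Taylor series.

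Points of space-time are $z=(x,t)\in\R^d\times\R$. The dual variables are $\zeta=(\xi,\sigma)$, and $\pi\zeta:=\xi$. The \emph{spectrum} of a function is the support of its Fourier transform, and $m(D)$ is the operator with multiplier $m$. If $G$ has spectrum in $\{|\sigma|\le2R\}$, then Bernstein's inequality gives
\begin{equation}\label{eq: bernstein}
\sup_{t\in\R}|G(x,t)|^p\lesssim R\int_\R|G(x,t)|^p\,dt.
\end{equation}

The argument involves a small number $0<\eps<1$, a spatial frequency $\lambda$ and a temporal frequency $R$. Constants implicit in $\lesssim$ never depend on $\lambda$ or $R$. We write $X\lessapprox Y$ if $X\lesssim\lambda^{C\eps}Y$ with $C$ depending only on $d$, $k$ and $q$.

\section{Initial reductions}\label{sec: reductions}

\subsection{Frequency localisation}
Theorem~\ref{thm: main} implies Theorem~\ref{thm: decay}. Indeed, if \eqref{eq: decay} holds with $q\ge2$ and $|\omega|=1$, then
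\[
\mu\{y:|\inn{\omega}{y}-c|\le\delta\}\lesssim\delta\int_{|s|\le1/\delta}|\widehat\mu(s\omega)|\,ds\lesssim\delta^{1/q}.
\]
For $\delta\le1/2$, the set in \eqref{eq: slab} meets the support of $\mu$ only if $|\xi|\gtrsim1$. Hence $h(\mu)\le q$.

From now on, fix $q\ge\max\{2,\lfloor d/2\rfloor\}$ for which \eqref{eq: slab} holds. We must bound $\cM$ on $L^p$ for $p>q$. By interpolation with $L^\infty$, we may assume $p\le q+1$.

Let $r\ge d+2$ be a large integer, to be chosen in terms of $\eps,d,k,q$. Take $\psi_0$ with $\widehat{\psi_0}\in C_c^\infty(-1,1)$ and $|\psi_0|\ge1$ on $[1,2]$, and put $\psi(t):=t^r\psi_0(t)$. Let $\Delta_\lambda$ be the smooth Littlewood--Paley projection to $\lambda/2\le|\xi|\le2\lambda$. Let $1=\sum_R\beta_R(\sigma)$ be a smooth dyadic partition of unity, where $\beta_1$ is supported in $|\sigma|\le2$ and $\beta_R$ in $R/2\le|\sigma|\le2R$ for $R=2,4,\dots$. Define
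\[
\cT_Rf:=\beta_R(D_t)\big[\psi(t)\cA_t\Delta_\lambda f(x)\big].
\]
This vanishes unless $R\lesssim\lambda$, and we only consider such $R$.

\begin{proposition}\label{prop: main}
For $\lambda\ge2$ and $2\le p\le q+1$,
\[
\|\cT_Rf\|_{L^p_xL^\infty_t}\lessapprox R^{1/p-1/q}\|f\|_{p}.
\]
\end{proposition}

\begin{proof}[Proposition~\ref{prop: main} $\implies$ the positive part of Theorem~\ref{thm: main}]
We may assume $\eps_0\le1$. By Plancherel's theorem and \eqref{eq: bernstein}, $\cT_R$ maps $L^2$ to $L^2_xL^\infty_t$ with norm $O(R^{1/2}\lambda^{-\eps_0})$. It is also uniformly bounded on $L^\infty$. So for $R\le\lambda^{\eps_0}$ its norm from $L^p$ to $L^p_xL^\infty_t$ is $O(\lambda^{-\eps_0/p})$. For larger $R$ we use Proposition~\ref{prop: main} with $\eps$ small. Summing in $R$, for $q<p\le q+1$ we find $c>0$ with
\begin{equation}\label{eq: local}
\Big\|\sup_{1\le t\le2}|\cA_t\Delta_\lambda f|\Big\|_p\lesssim\lambda^{-c}\|f\|_p.
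\end{equation}
Now $\cM f$ is dominated by a multiple of the Hardy--Littlewood maximal function plus
\[
\sum_{\lambda\ge2\text{ dyadic}}\Big(\sum_{i\in\Z}\ \sup_{2^i\le t\le2^{i+1}}|\cA_t\Delta_{2^{-i}\lambda}f|^p\Big)^{1/p}.
\]
Since $\sum_i\|\Delta_{2^i}f\|_p^p\lesssim\|f\|_p^p$ for $p\ge2$, rescaling \eqref{eq: local} completes the proof.
\end{proof}

\subsection{Reduction to holomorphic data}
Proposition~\ref{prop: main} is trivial for bounded $\lambda$, so assume that $\lambda$ is large. Fix $\chi\in C_c^\infty(\frac14Q)$ whose translates by $\frac18\Z^k$ sum to one. Use it to split the integral over $\R^k$ into $O(\lambda^{k\eps})$ pieces at scale $\lambda^{-\eps}$. It suffices to estimate one piece.

Near this piece, replace $\Phi$ and $\rho$ by their Taylor polynomials of degree $\lceil4/\eps\rceil$. The errors are $O(\lambda^{-4})$. By \eqref{eq: bernstein}, this changes the operator by $O(\lambda^{-2})$ in the relevant norm, which is acceptable. Finally, rescale the piece to unit size and absorb the Jacobian into the density.

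We keep the names $\Phi$ and $\rho$ for the new data. They are real, holomorphic and $O(1)$ on $\D$, and now
\[
\cA_tf(x)=\int f(x-t\Phi(u))\chi(u)\rho(u)\,du.
\]
Put $\Gamma:=(\Phi,1)$ and $d\nu:=\one_Q|\rho|\,du$. By \eqref{eq: slab} and the accuracy of the approximation,
\begin{equation}\label{eq: slab2}
\nu\{u:|\inn{\zeta}{\Gamma(u)}|\le s\}\lesssim(s/R)^{1/q}
\quad\text{if } s\ge1,\ |\xi|\le4\lambda,\ \sigma\in\operatorname{supp}\beta_R.
\end{equation}
For $R=1$ this holds simply because $\nu(Q)\lesssim1$.

\section{The proof of Proposition~\ref{prop: main}}\label{sec: main}

\subsection{Setting up the induction scheme}
We decompose symbols $a(u,\zeta)$ into pieces, each adapted to an analytic chart in $u$ and an ellipsoid in $\zeta$.

\begin{definition}\label{def: tile}
A \emph{tile} $\theta=(\phi,T,\tau,a,B)$ consists of the following.
\begin{enumerate}[a)]
\item A real, injective, holomorphic map $\phi\colon\D\to\D$ with $|\det\phi'|\le1$ and $U:=\phi(Q)\subseteq Q$.
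\item A matrix $T\in GL_{d+1}(\R)$ and a number $\tau>0$ with $|T^\top\Gamma\circ\phi|\le\tau$ on $\D$.
\item A smooth, non-zero function $a(u,\zeta)$, with values in $[0,1]$, supported in $\phi(\frac12Q)\times T\mathbb B$. We write $Z$ for the projection of its support to the $\zeta$ variable.
\item A number $B>0$ such that
\begin{equation}\label{eq: tile slab}
\nu\{u\in U:|\inn{\zeta}{\Gamma(u)}|\le s\}\le Bs^{1/q}\qquad\text{for all }\zeta\in Z,\ s\ge1.
\end{equation}
\end{enumerate}
We write $[a]$ for the $C^r$ norm of $(v,\zeta)\mapsto a(\phi(v),T\zeta)$ on $Q\times\R^{d+1}$, and we set $w:=\sup_\D|(\rho\circ\phi)\det\phi'|$. Subscripts indicate the tile when necessary.
\end{definition}

Taking $s=\max\{1,\tau\}$ in \eqref{eq: tile slab} gives
\begin{equation}\label{eq: mass}
\nu(U)\le B\max\{1,\tau\}^{1/q}.
\end{equation}
For a function $F$ and a positive function $V$ on $\R^{d+1}$, define
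\[
\mathcal B(F,V):=\int_{\R^{d+1}}\frac{|F|^{2q}}{V^{q-1}}.
\]

\begin{proposition}[Inductive step]\label{prop: step}
Let $0<\eta<1/2$. There is a constant $K_*$, depending only on $\eta,r,d,k,q$, with the following property. Every tile $\theta$ with $\tau_\theta\ge K_*$ and $\nu(U_\theta)>0$ has a finite collection of tiles $b$, called its children. Each child carries a number $K_b\in[2,K_*]$ and is labelled stationary or non-stationary, and the following hold.
\begin{enumerate}[i)]
\item We have $a_\theta=\sum_ba_b$ on the set where $|\inn{\zeta}{\Gamma(u)}|\le1$. Moreover, $\phi_b(\D)\subseteq\phi_\theta(\D)$, $Z_b\subseteq Z_\theta$, $\|T_\theta^{-1}T_b\|\le K_b^\eta$ and $[a_b]\le K_b^\eta[a_\theta]$.
\item We have $\sum_bK_b^{-\eta}\one_{U_b}\le\one_{U_\theta}$ and $\sum_bK_b^{-k-1}\le1/2$.
\item Each child satisfies one of the two sets of conditions
\begin{align*}
&\tau_b\le K_b^{-1/2}\tau_\theta,&&w_b\le w_\theta,&&B_b\ge K_b^{-k}B_\theta;\\
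&\tau_b=\tau_\theta,&&w_b\le K_b^{-1}w_\theta,&&B_b=B_\theta.
\end{align*}
\item Suppose that $F_b\in L^{2q}$ has spectrum in $Z_b$, and that $V_b>0$ satisfies
\begin{equation}\label{eq: moderate}
V_b(z)\le\big(1+K_*^{-1}|T_\theta^\top(z-z')|\big)^{d+2}V_b(z')\qquad\text{for all }z,z'.
\end{equation}
Then, with the sums taken over any non-empty set of children,
\[
B_\theta^{-q}\,\mathcal B\Big(\sum_bF_b,\sum_bV_b\Big)\le\sum_bK_b^\eta B_b^{-q}\,\mathcal B(F_b,V_b).
\]
\item For every $\xi\in\R^d$,
\[
\sum_{b\text{ stationary},\ \xi\in\pi Z_b}K_b^{-\eta}B_b\le B_\theta.
\]
If $b$ is non-stationary and $\zeta\in Z_b$, then $|\partial_1\inn{\zeta}{\Gamma\circ\phi_b}|\ge\tau_\theta/K_*$ on $Q$.
\end{enumerate}
\end{proposition}

The proof is given in \S\ref{sec: step}. For the rest of this section we take it for granted.

\subsection{Iterating the decomposition}
Set $\eta:=\eps/(4k+8)$ and fix $R$. Choose smooth cutoffs $\chi_0$ and $\chi_1$ with values in $[0,1]$, where $\chi_0=1$ on $\frac14Q$ with support in $\frac12Q$, and $\chi_1=1$ on $\{|\xi|\le2\}$ with support in $\{|\xi|\le4\}$. By \eqref{eq: slab2}, the symbol
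\[
a_0(u,\zeta):=\chi_0(u)\chi_1(\xi/\lambda)\beta_R(\sigma)
\]
belongs to a tile, the \emph{root}, with
\[
\phi_0=\mathrm{id},\quad T_0=\operatorname{diag}(8\lambda,\dots,8\lambda,4R),\quad\tau_0\sim\lambda,\quad B_0\sim R^{-1/q},\quad[a_0]+w_0\lesssim1.
\]

Call a tile a \emph{leaf} if
\begin{equation}\label{eq: leaf}
\nu(U)\le\lambda^\eps B.
\end{equation}
By \eqref{eq: mass}, any other tile has $\tau\ge\lambda^\eps\ge K_*$, so Proposition~\ref{prop: step} applies to it. Starting from the root, subdivide every tile that is not a leaf. Let $\mathsf K_\theta$ be the product of the numbers $K_b$ along the path from the root to $\theta$. We claim that
\begin{equation}\label{eq: depth}
\mathsf K_\theta\le\lambda^{2k+4},\qquad\text{and hence}\qquad\mathsf K_\theta^\eta\le\lambda^{\eps/2}.
\end{equation}

Suppose first that $\theta$ is not a leaf. Write $\mathsf K_\theta=\mathsf K'\mathsf K''$ according to the two alternatives in iii). Since $\tau_\theta\ge1$, we have $\mathsf K'\le\tau_0^2$. Also,
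\[
2^kw_0/\mathsf K''\ge2^kw_\theta\ge\nu(U_\theta)\ge B_\theta\ge(\mathsf K')^{-k}B_0.
\]
Thus $\mathsf K_\theta\lesssim\lambda^{2k+3}$. Passing to a child costs a factor of at most $K_*$, so \eqref{eq: depth} follows for large $\lambda$.

In particular, the tree is finite. By ii) we have $\sum_\theta\mathsf K_\theta^{-k-1}\le2$, so it contains at most $\lambda^{C_k}$ tiles, with $C_k$ depending only on $k$. Iterating i) and ii), and using $\ell$ to denote leaves, we also obtain
\begin{equation}\label{eq: tree}
[a_\theta]\lesssim\lambda^\eps,\qquad\sum_\ell\one_{U_\ell}\le\lambda^\eps,\qquad
\|T_\theta^{-1}T_\ell\|\le\lambda^{\eps/2}\ \text{ if $\ell$ descends from $\theta$}.
\end{equation}
Since $r\ge d+2$, the kernel of $a_\ell(u,D)$ is bounded by a constant multiple of
\begin{equation}\label{eq: kernel}
\lambda^\eps\one_{U_\ell}(u)\,|\det T_\ell|\,(1+|T_\ell^\top z|)^{-d-2}.
\end{equation}

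\subsection{A Nikodym maximal estimate}
Call a function $F(z,u)$ on $\R^{d+1}\times Q$ \emph{admissible} if it vanishes for $u\notin\frac14Q$ and $F(\cdot,u)$ has spectrum in
\[
\Pi_u:=\{\zeta:|\xi|\le2\lambda,\ |\inn{\zeta}{\Gamma(u)}|\le1\}.
\]
Informally, $|F(\cdot,u)|$ is then constant on $\lambda^{-1}$-tubes in the direction $\Gamma(u)$. Define
\[
\cN F(x):=\sup_{t\in\R}\Big|\int F(x,t,u)\,d\nu(u)\Big|.
\]

\begin{proposition}\label{prop: nikodym}
If $F$ is admissible, then $\|\cN F\|_{L^{q+1}(\R^d)}\lessapprox\|F\|_{L^{q+1}(dz\,d\nu)}$.
\end{proposition}

\begin{proof}
Let $\mathfrak N$ be the best constant in this inequality. It is finite by \eqref{eq: bernstein}. Let $F$ be admissible with norm one.

We first construct the weights. Each $\Pi_u$ is a linear image of a fixed cylinder. Hence there are kernels $\kappa_u\ge0$, with $\|\kappa_u\|_1\lesssim1$ and spectrum in $\Pi_u$, such that
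\[
|F(\cdot,u)|\le\widetilde F(\cdot,u):=\kappa_u*|F(\cdot,u)|.
\]
For the fixed cylinder, take a large multiple of the convolution of $(1+|z|)^{-d-2}$ with a non-negative Schwartz function of small spectrum. This majorises a reproducing kernel.

Fix $R$ and consider the corresponding tree. For a tile $\theta$ and a leaf $\ell$, put
\[
F_\theta:=\int a_\theta(u,D)F(\cdot,u)\,d\nu(u),\qquad
V_\ell:=\int_{U_\ell}W_\ell*\widetilde F(\cdot,u)\,d\nu(u),
\]
where
\[
W_\ell(z):=\lambda^{-(d+1)\eps}|\det T_\ell|\,(1+\lambda^{-\eps}|T_\ell^\top z|)^{-d-2}.
\]
Let $V_\theta$ be the sum of $V_\ell$ over the leaves descending from $\theta$. By \eqref{eq: kernel} we have $|F_\ell|\lessapprox V_\ell$. If $\theta$ is not a leaf, then $F_\theta=\sum_bF_b$ by i).

Each $V_\theta$ is either everywhere positive or identically zero. In the latter case $F_\theta=0$, and we omit $\theta$. By \eqref{eq: tree}, if $\ell$ descends from $\theta$, then
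\[
\lambda^{-\eps}|T_\ell^\top z|\le\lambda^{-\eps/2}|T_\theta^\top z|\le K_*^{-1}|T_\theta^\top z|.
\]
So \eqref{eq: moderate} holds at every tile. Iterating iv) and using \eqref{eq: depth},
\[
B_0^{-q}\mathcal B(F_0,V_0)\lessapprox\sum_\ell B_\ell^{-q}\mathcal B(F_\ell,V_\ell)\lessapprox\sum_\ell B_\ell^{-q}\|V_\ell\|_{q+1}^{q+1}.
\]
The inequalities of Young and H\"older give
\[
\|V_\ell\|_{q+1}^{q+1}\lesssim\nu(U_\ell)^q\int_{U_\ell}\|F(\cdot,u)\|_{q+1}^{q+1}\,d\nu(u).
\]
By \eqref{eq: leaf} and \eqref{eq: tree}, we conclude that
\begin{equation}\label{eq: bellman}
\mathcal B(F_0,V_0)\lessapprox B_0^q\sim R^{-1}.
\end{equation}

Write $G^*(x):=\sup_t|G(x,t)|$. Since $F_0$ has spectrum in $\{|\sigma|\le2R\}$, the estimates \eqref{eq: bernstein} and \eqref{eq: bellman} imply that $\int(F_0^*)^{2q}(V_0^*)^{1-q}\,dx\lessapprox1$. By H\"older's inequality,
\[
\|F_0^*\|_{q+1}^{2q}\le\|V_0^*\|_{q+1}^{q-1}\int(F_0^*)^{2q}(V_0^*)^{1-q}\,dx\lessapprox\|V_0^*\|_{q+1}^{q-1}.
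\]
On the other hand, $V_0^*=\cN H$ for the admissible function
\[
H(\cdot,u):=\sum_\ell\one_{U_\ell}(u)\,W_\ell*\widetilde F(\cdot,u),
\]
whose norm is $\lessapprox1$ by \eqref{eq: tree}. Therefore $\|F_0^*\|_{q+1}\lessapprox\mathfrak N^{(q-1)/(2q)}$.

Finally, $\cN F$ is at most the sum of the functions $F_0^*$ over $O(\log\lambda)$ values of $R$. Thus $\mathfrak N\lessapprox\mathfrak N^{(q-1)/(2q)}$, and so $\mathfrak N\lessapprox1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop: main}}
Consider the admissible function
\[
F_f(x,t,u):=\chi(u)\operatorname{sgn}(\rho(u))\,\psi(t)\,\Delta_\lambda f(x-t\Phi(u)).
\]
Its Fourier transform in $z$ is $\chi(u)\operatorname{sgn}(\rho(u))\,\widehat{\Delta_\lambda f}(\xi)\,\widehat\psi(\inn{\zeta}{\Gamma(u)})$, and
\[
\cT_Rf=\int a_0(u,D)F_f(\cdot,u)\,d\nu(u).
\]
Let $a^\sharp$ be the sum of $a_\ell$ over the leaves reached from the root through stationary children only. Write $\cT_R=\cT_{\mathrm{main}}+\cT_{\mathrm{err}}$, where $\cT_{\mathrm{main}}$ is obtained by replacing $a_0$ with $a^\sharp$.

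\medskip\noindent\emph{The main term.}
By i), we have $0\le a^\sharp(u,\cdot)\le1$ on $\Pi_u$. Iterating v) and using \eqref{eq: leaf} gives, for every $\xi$,
\begin{equation}\label{eq: few}
\nu\{u:a^\sharp(u,\xi,\cdot)\not\equiv0\}\lessapprox B_0\sim R^{-1/q}.
\end{equation}
By Plancherel's theorem, the map $f\mapsto a^\sharp(u,D)F_f$ therefore has norm $\lessapprox R^{-1/(2q)}$ from $L^2$ to $L^2(dz\,d\nu)$. By \eqref{eq: tree} and \eqref{eq: kernel}, its norm on $L^\infty$ is $\lessapprox1$. Interpolating and applying Proposition~\ref{prop: nikodym},
\[
\|\cT_{\mathrm{main}}f\|_{L^{q+1}_xL^\infty_t}\lessapprox R^{-\frac1{q(q+1)}}\|f\|_{q+1}=R^{\frac1{q+1}-\frac1q}\|f\|_{q+1}.
\]
Next, \eqref{eq: few} and Minkowski's inequality in $L^2(d\sigma)$ give $\|\cT_{\mathrm{main}}f\|_{L^2(dz)}\lessapprox R^{-1/q}\|f\|_2$. By \eqref{eq: bernstein},
\[
\|\cT_{\mathrm{main}}f\|_{L^2_xL^\infty_t}\lessapprox R^{\frac12-\frac1q}\|f\|_2.
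\]
Interpolation yields the required bound for $2\le p\le q+1$.

\medskip\noindent\emph{The error term.}
The Fourier transform of $\cT_{\mathrm{err}}f$ is $\widehat{\Delta_\lambda f}(\xi)$ times a sum of at most $\lambda^{C_k}$ integrals
\[
\int a_b(u,\zeta)\chi(u)\rho(u)\,\widehat\psi(\inn{\zeta}{\Gamma(u)})\,du,
\]
where $b$ is a non-stationary child of some tile $\theta$. Substitute $u=\phi_b(v)$. By \eqref{eq: tree} and Cauchy's estimates, the amplitude has $C^r$ norm $O(\lambda^\eps)$.

For $\zeta\in Z_b$, the function $g:=\tau_\theta^{-1}\inn{\zeta}{\Gamma\circ\phi_b}$ is bounded by one on $\D$, and $|\partial_1g|\ge K_*^{-1}$ on $Q$. Since $\widehat\psi$ is the $r$-th derivative of a bounded function, integrating by parts $r$ times shows that the integral is $O(\lambda^\eps\tau_\theta^{-r})=O(\lambda^{1-\eps r})$. Hence $\cT_{\mathrm{err}}$ maps $L^2$ to $L^2_xL^\infty_t$ with norm $O(\lambda^{C_k+2-\eps r})$.

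Being equal to $\cT_R-\cT_{\mathrm{main}}$, it has norm $\lessapprox1$ on $L^\infty$. If $r$ is large enough, its norm from $L^p$ to $L^p_xL^\infty_t$ is thus $O(\lambda^{-1})$ for $2\le p\le q+1$. This completes the proof. \qed

\section{The proof of Proposition~\ref{prop: step}}\label{sec: step}

We first prove three preparatory results. They are then used to build local decompositions, which are assembled by compactness.

\subsection{Decoupling}
Given functions $F_b$, we say that they \emph{decouple with constant $\mathfrak D$} if
\[
\Big\|\sum_bF_b\Big\|_{2q}^{2q}\le\mathfrak D\Big(\sum_b\|F_b\|_{2q}^2\Big)^q.
\]

\begin{theorem}[Bourgain--Demeter--Guth]\label{thm: bdg}
Let $j,L\ge1$ be integers, let $C\ge1$ and let $\eta>0$. Let $\zeta\mapsto p_\zeta$ be an affine map from $\R^{d+1}$ to the monic polynomials of degree $j$ in one variable. Suppose that, for $0\le i\le L$, every $\zeta$ in the spectrum of $F_i$ satisfies
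\[
|p_\zeta^{(l)}(i/L)|\le CL^{l-j}\qquad\text{for }0\le l<j.
\]
Then the $F_i$ decouple with constant $O_{C,\eta,j,q}(L^{(q-j)_++\eta})$.
\end{theorem}

The conditions on $p_\zeta$ describe bounded dilates of the standard boxes attached to the moment curve $s\mapsto(x-s)^j$. For these boxes, \cite{BDG} gives the stronger exponent $(q-j(j+1)/2)_++\eta$; see \cite{GLYZ} for the formulation with boxes. The estimate lifts through an arbitrary affine map by Fubini's theorem.

For a non-zero form $P$ of degree $j\ge1$ on $\R^m$, define
\[
e(P):=q(m-1)+(q-j)_+-\begin{cases}0&\text{if $P$ is a pure power},\\1&\text{otherwise.}\end{cases}
\]
Note that $P$ is a pure power exactly when its derivatives of order $j-1$ span a line. We say that a function $g$ is \emph{$\kappa$-close to $P$} on a set if $|\partial^\alpha g-\partial^\alpha P|\le\kappa$ there for all $|\alpha|=j$.

\begin{lemma}\label{lem: decoupling}
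Suppose that $P(e_1)\ne0$ and $\eta>0$. There is $\kappa>0$ such that the following holds for all $C,K\ge1$ and all smooth $\gamma\colon[-1,1]^m\to\R^{d+1}$. Let $b$ range over $(4K)^{-1}\Z^m\cap[-1,1]^m$. Suppose that, for every $\zeta$ in the spectrum of $F_b$, the function $g=\inn{\zeta}{\gamma}$ is $\kappa$-close to $P$ on $[-1,1]^m$ and satisfies
\begin{equation}\label{eq: jets}
|\partial^\alpha g(b)|\le CK^{|\alpha|-j}\qquad\text{for }|\alpha|<j.
\end{equation}
Then the $F_b$ decouple with constant $O_{C,\eta,P,q}(K^{e(P)+\eta})$.
\end{lemma}

\begin{proof}
We use the iteration of Pramanik--Seeger \cite{PS}. Let $L$ be a large integer and put $\kappa:=L^{-j}$. Consider a cube $c+[0,l]^m\subseteq[-1,1]^m$ with $l\ge CL^j/K$. Divide it into $L^m$ subcubes and group the $F_b$ accordingly. We claim that the groups decouple with constant $O(L^{e(P)+\eta/2})$, where the implicit constant depends only on $\eta$, $P$ and $q$.

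For large $L$ this is at most $L^{e(P)+\eta}$. Iterating the claim down to cubes of side $O_{C,L}(K^{-1})$, which contain $O_{C,L}(1)$ points $b$, then proves the lemma.

Let $p_\zeta$ be the sum of $P$ and the Taylor polynomial of degree $j-1$ at the origin of $x\mapsto l^{-j}g(c+lx)$. This is an affine function of $\zeta$. If $b=c+ls$ and $\zeta$ lies in the spectrum of $F_b$, then Taylor's theorem at $b$ gives
\begin{equation}\label{eq: model}
p_\zeta(x)=P(x-s)+O(L^{-j}),
\end{equation}
where the error is a polynomial of degree less than $j$ with coefficients of this size.

Arrange the subcubes in $L^{m-1}$ rows parallel to $e_1$. In a fixed row, the subcubes have corners $c+l(i/L,s')$ with $s'$ fixed. By \eqref{eq: model}, Theorem~\ref{thm: bdg} applies to the monic polynomials $p_\zeta(\cdot,s')/P(e_1)$. So each row decouples with constant $O(L^{(q-j)_++\eta/4})$. By the Cauchy--Schwarz inequality, the rows decouple from one another with constant $L^{q(m-1)}$. This proves the claim for pure powers.

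If $P$ is not a pure power, there is a homogeneous differential operator $\mathfrak d$ of order $j-1$, with constant coefficients, such that $\mathfrak dP$ is a non-zero linear form vanishing at $e_1$. By \eqref{eq: model},
\[
(\mathfrak dp_\zeta)(0)=-(\mathfrak dP)(s)+O(L^{-1}).
\]
This affine function of $\zeta$ is constant on each row up to $O(L^{-1})$. It sorts the rows into $O(L)$ classes, each with $O(L^{m-2})$ members. Apply the case $j=1$ of Theorem~\ref{thm: bdg} to the classes, and the Cauchy--Schwarz inequality within each class. The rows then decouple with constant $O(L^{q-1+\eta/4}L^{q(m-2)})$, which saves the required factor of $L$.
\end{proof}

\subsection{Sublevel sets}
Call a non-zero form of degree $j\ge1$ \emph{mild} if either $j\le q$, or $j\le q+1$ and the form is not a pure power.

\begin{lemma}\label{lem: sublevel}
Let $P$ be a mild form of degree $j$ on $\R^k$ with $P(e_1)\ne0$. Then $e(P)\le qk-j$. Moreover, there is $\kappa>0$ with the following property. If $g$ is $\kappa$-close to $P$ on $2Q$ and $\|g\|_{C^j(2Q)}\le C$, then for $0<\delta\le1$:
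\begin{enumerate}[a)]
\item the set $\{v\in Q:|g(v)|\le\delta\}$ has measure $O_{C,P}(\delta^{1/q})$;
\item the set $\{v\in Q:|\nabla^{j-1}g(v)|\le\delta\}$ can be covered by $O_P(\delta^{j/q-k})$ balls of radius $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bound for $e(P)$ is immediate from the definitions. If $j\le q$, both a) and b) follow from $|\partial_1^jg|\gtrsim1$. The van der Corput sublevel estimate gives measure $O(\delta^{1/j})$, and $O(\delta^{1-k})$ balls suffice in b).

Otherwise $3\le j\le q+1$ and $P$ is not a pure power. The operators $\partial_e^{j-1}$, $e\in\R^k$, span the homogeneous operators of order $j-1$. Hence there are unit vectors $e,e'$ such that the differential of
\[
H:=(\partial_e^{j-1}g,\ \partial_{e'}^{j-1}g)
\]
is within $O(\kappa)$ of a fixed surjection. Thus $\{|H|\le\delta\}$ is covered by $O(\delta^{2-k})$ balls of radius $\delta$. This gives b), since $j\le2q$.

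For dyadic $s\lesssim1$, cover $\{|H|\sim s\}$ by $O(s^{2-k})$ balls of radius comparable to $s$, on each of which one component of $H$ has size $\gtrsim s$. The van der Corput estimate, applied on lines parallel to $e$ or $e'$, bounds the measure in a) by a multiple of
\[
\sum_{s\lesssim1}s^{2-k}s^{k-1}(\delta/s)^{1/(j-1)}\lesssim\delta^{1/(j-1)}\le\delta^{1/q}.\qedhere
\]
\end{proof}

\subsection{Hyperplanes of high order of contact}
Let $\gamma$ be a real analytic map from an open subset of $\R^k$ to $\R^{d+1}$, and let $\Sigma$ be a connected, embedded, analytic submanifold of its domain. Points count as submanifolds. For $v\in\Sigma$, set
\[
E_i(v):=\{\zeta\in\R^{d+1}:\inn{\zeta}{\gamma}|_\Sigma\text{ vanishes to order at least $i$ at }v\}.
\]
We call $\Sigma$ \emph{regular} if, for each $i\le d+2$, the dimension of $E_i(v)$ is constant and the map $v\mapsto E_i(v)$ into the Grassmannian has constant rank.

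\emph{The domain of $\gamma$ is a countable union of regular submanifolds.} To see this, induct on the dimension of a submanifold. The dimensions above are locally constant outside the zero sets of certain non-zero analytic minors, and on the remaining open set the same is true of the ranks. The zero set of a non-zero analytic function $h$ on a connected chart is contained in the union of the hypersurfaces $\{\partial^\alpha h=0,\ \nabla\partial^\alpha h\ne0\}$. The induction hypothesis applies to these.

Suppose that $\Sigma$ is regular, and work in local coordinates on it. For $\zeta\in E_i(v)$, let $P_i\zeta$ be the term of degree $i$ in the Taylor series of $\inn{\zeta}{\gamma}$ at $v$. Let $\zeta(v)$ be a smooth section of $E_i$, with $i\ge1$. Differentiating the identities $\inn{\zeta(v)}{\partial^\alpha\gamma(v)}=0$, $|\alpha|<i$, in a direction $e$ gives
\begin{equation}\label{eq: transversality}
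\partial_e\zeta\in E_{i-1},\qquad P_{i-1}(\partial_e\zeta)=-\partial_e(P_i\zeta).
\end{equation}
For dimensional reasons, $E_i=E_{i+1}$ for some $i\le d+1$. By \eqref{eq: transversality}, this space does not depend on $v$. It is therefore the space $E_\infty$ of those $\zeta$ for which $\inn{\zeta}{\gamma}$ vanishes identically on $\Sigma$. In particular, every finite order of vanishing on $\Sigma$ is at most $d$.

The next lemma is the only place where we use $q\ge\lfloor d/2\rfloor$.

\begin{lemma}\label{lem: rank one}
Let $\Sigma$ be regular, and suppose that $\inn{\zeta_0}{\gamma}|_\Sigma$ has a leading form at $v_0$ which has degree $j\ge1$ and is not mild. Then the map $v\mapsto E_j(v)$ has rank one.
\end{lemma}

\begin{proof}
Let $G_i:=P_iE_i(v_0)$, so that $G_i\cong E_i(v_0)/E_{i+1}(v_0)$. By \eqref{eq: transversality}, we have $\partial_eG_i\subseteq G_{i-1}$, and the differential of $E_j$ at $v_0$ has kernel $\{e:\partial_eG_j=0\}$. It suffices to show that $G_j$ is spanned by a single pure power. Suppose that it is not.

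Let $G_i'\subseteq G_i$ be the span of the derivatives of order $j-i$ of the members of $G_j$. These spaces are non-zero for $0\le i\le j$. We claim that $\dim G'_i\ge2$ for $1\le i\le j-1$.

If $G_i'$ were a line, a non-zero member of $G'_{i+1}$ would have proportional first derivatives, and so would be a pure power. Then $G_i'$ would be spanned by $\omega^i$ for a linear form $\omega$. For $P\in G_j$ and $e\in\ker\omega$, all derivatives of order $j-i$ of $\partial_eP$ would vanish. As $j-i\le j-1$, this forces $\partial_eP=0$. Thus $G_j$ would be spanned by $\omega^j$, contrary to assumption.

It follows that
\[
d+1\ge\sum_{i=0}^j\dim G_i\ge2j-1+\dim G_j.
\]
On the other hand, $j>q\ge\lfloor d/2\rfloor$ implies $d+1\le2\lfloor q\rfloor+2\le2j$. Hence $\dim G_j=1$ and $j=\lfloor q\rfloor+1$. But then $G_j$ is spanned by the given leading form. This form has degree at most $q+1$ and is not mild, so it is a pure power. This is a contradiction.
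\end{proof}

\subsection{Local models}\label{subsec: models}
Let $\mathfrak K$ be the set of pairs $(\gamma,\varrho)$ of real holomorphic maps $\gamma\colon\D\to\mathbb C^{d+1}$ and $\varrho\colon\D\to\mathbb C$, both bounded by one. By Montel's theorem, $\mathfrak K$ is compact for locally uniform convergence. A tile as in Proposition~\ref{prop: step} determines the element
\[
\gamma:=\tau^{-1}T^\top\Gamma\circ\phi,\qquad\varrho:=w^{-1}(\rho\circ\phi)\det\phi'
\]
of $\mathfrak K$. The proposition remains true when $K_*$ is increased. It therefore suffices to fix $(\bar\gamma,\bar\varrho)\in\mathfrak K$ and to treat the tiles for which $(\gamma,\varrho)$ lies in some neighbourhood of this pair. The constant $K_*$ may now depend on $(\bar\gamma,\bar\varrho)$.

We work in the coordinates of the tile, in which $(v,\zeta)$ represents $(\phi(v),T\zeta)$. Consider the compact set
\[
X:=\{(v,\zeta)\in\tfrac12Q\times\mathbb B:\inn{\zeta}{\bar\gamma(v)}=0\}.
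\]
Fix a countable cover of $\frac12Q$ by submanifolds that are regular for $\bar\gamma$, and assign to each point one member containing it.

To each $(v_0,\zeta_0)\in X$ we attach a \emph{model}. It has an integer $j\ge1$ and a real biholomorphic map $\Psi$ with $\Psi(0)=v_0$. For each $K\ge2$, it also has a diagonal matrix $\Lambda$ and a finite set $\mathfrak B\subseteq Q$. Let $\Sigma$ be the submanifold assigned to $v_0$ and let $m$ be its dimension. There are three cases.

\medskip\noindent\emph{Case 1: the leading form of $\inn{\zeta_0}{\bar\gamma}$ at $v_0$ exists and is mild.} Let $j$ be its degree. Take $\Psi$ to be affine and such that, in the new coordinates, the leading form $P$ has $P(e_1)\ne0$. Put
\[
\Lambda:=K^{-1}I_k,\qquad\mathfrak B:=(4K)^{-1}\Z^k\cap Q.
\]

\medskip\noindent\emph{Case 2: Case 1 fails, and $\inn{\zeta_0}{\bar\gamma}|_\Sigma$ vanishes to finite order $j$ at $v_0$.} Here $j>q$. If $j\le q+1$, then the leading form on $\Sigma$ is the restriction of the leading form on $\R^k$, and so is a pure power. Hence Lemma~\ref{lem: rank one} applies.

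By the constant rank theorem, we can choose $\Psi$ so that $\Sigma$ is given locally by $y_{m+1}=\dots=y_k=0$ and $E_j$ depends only on $y_1$. Then $\inn{\zeta_0}{\bar\gamma\circ\Psi}$ is divisible by $y_1^j$ on $\Sigma$, so it vanishes to order exactly $j$ along the $y_1$-axis. Put $P(y_1):=y_1^j$ and
\[
\Lambda:=\operatorname{diag}(K^{-1},I_{m-1},K^{-j}I_{k-m}),\qquad\mathfrak B:=(4K)^{-1}\Z e_1\cap Q.
\]

\medskip\noindent\emph{Case 3: Case 1 fails, and $\zeta_0\in E_\infty$.} Choose $\Psi$ so that $\Sigma$ is given locally by $y_{m+1}=\dots=y_k=0$. Put $j:=1$ and
\[
\Lambda:=\operatorname{diag}(I_m,K^{-1}I_{k-m}),\qquad\mathfrak B:=\{0\}.
\]

\medskip
By composing $\Psi$ with a small dilation, we may assume that it is biholomorphic near the closure of $2\D$, that $|\det\Psi'|\le1$ there, and that $\Psi(2\D)$ lies within distance $1/4$ of $v_0$. In Cases 1 and 2, the same dilation allows us to choose $c\ne0$ and $\varsigma>0$ such that
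\begin{equation}\label{eq: pinned}
g:=c\inn{\zeta}{\gamma\circ\Psi}\text{ is $\kappa$-close to $P$ on $3Q$ whenever }|\zeta-\zeta_0|\le3\varsigma,
\end{equation}
for all $\gamma$ near $\bar\gamma$. In Case 2, $g$ is understood to be restricted to the $y_1$-axis. The number $\kappa$ is taken small enough for Lemma~\ref{lem: decoupling} with $\eta/2$ in place of $\eta$, for Lemma~\ref{lem: sublevel} in Case 1, and to ensure $|\partial_1^jg|\gtrsim1$. In Case 3 put $\varsigma:=1$.

The \emph{core} of the model is the set of $(v,\zeta)\in X$ with $v\in\Psi(\frac18Q)$ and $|\zeta-\zeta_0|<\varsigma$ for which, in the three respective cases,
\[
\inn{\zeta}{\bar\gamma}\text{ vanishes to order}\ge j\text{ at }v;\qquad v\in\Sigma,\ \zeta\in E_j(v);\qquad v\in\Sigma,\ \zeta\in E_\infty.
\]
The core does not depend on $K$. In the rest of this subsection, constants may depend on the model but not on $K$.

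For $b\in\mathfrak B$, let $\Psi_b(y):=\Psi(b+\Lambda y)$. If $(v,\zeta)$ lies in the core and $v\in\Psi_b(Q)$, then
\begin{equation}\label{eq: small}
|\inn{\zeta}{\bar\gamma\circ\Psi_b}|\le C_1K^{-j}\qquad\text{on }\D.
\end{equation}
In Cases 1 and 3 this is Taylor's theorem. In Case 2, write $v=\Psi(y^*)$. The function $\inn{\zeta}{\bar\gamma\circ\Psi}$ is divisible by $(y_1-y_1^*)^j$ on $\Sigma$, and the last $k-m$ coordinates contribute a further $O(K^{-j})$.

Let $\Omega_b$ be the symmetric convex body of those $\zeta\in\mathbb B$ which satisfy \eqref{eq: small}. By John's theorem, there is an invertible matrix $S_b$ with
\[
2\Omega_b\subseteq S_b\mathbb B\subseteq2\sqrt{d+1}\,\Omega_b.
\]
Thus $\|S_b\|\lesssim1$. Whenever $|\gamma-\bar\gamma|\le K^{-j}$ on $\frac12\D$, we also have
\begin{equation}\label{eq: child size}
|S_b^\top\gamma\circ\Psi_b|\le C_2K^{-j}\qquad\text{on }\D.
\end{equation}

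Choose a product bump function $\vartheta\ge0$, supported in $\frac12Q$, as follows. In each coordinate along which $\mathfrak B$ varies, the translates of its factor by $\frac14\Z$ sum to one. Each other factor is at most one and equals one on $[-\frac14,\frac14]$. Let $\beta\in C_c^\infty(\mathbb B)$ take values in $[0,1]$ and equal one on $\frac34\mathbb B$. Define
\[
\Theta_b(v,\zeta):=\vartheta(\Psi_b^{-1}v)\,\beta(S_b^{-1}\zeta)\,\beta\Big(\frac{\zeta-\zeta_0}{2\varsigma}\Big),\qquad\Theta:=\sum_{b\in\mathfrak B}\Theta_b.
\]
Then $0\le\Theta\le1$, and by \eqref{eq: small},
\begin{equation}\label{eq: covers}
\text{for every $K$, we have $\Theta=1$ on an open neighbourhood of the core.}
\end{equation}
The functions $(y,\zeta)\mapsto\Theta_b(\Psi_by,S_b\zeta)$ have $C^r$ norm $O(1)$, and the sets $\Psi_b(Q)$ have overlap $O(1)$.

\subsection{Proof of Proposition~\ref{prop: step}}
Suppose first that $\bar\varrho\equiv0$. Take the charts $\Psi_b(y):=b+y/4$ for $b\in\frac1{16}\Z^k\cap\frac34Q$, and split $a$ by a fixed partition of unity on $\frac12Q$ subordinate to the sets $\Psi_b(\frac12Q)$. Let $\phi_b:=\phi\circ\Psi_b$, keep $T$, $\tau$ and $B$ unchanged, and label all children stationary. There are $O(1)$ children, so i), ii), iv) and v) hold if every $K_b$ equals a large constant $K$. If $\varrho$ is close enough to zero, then $w_b\le w/K$, which is the second alternative in iii).

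Now suppose that $\bar\varrho\not\equiv0$. For $\varrho$ near $\bar\varrho$ we have $\nu(U)=w\int_Q|\varrho|\gtrsim w$. By \eqref{eq: mass},
\begin{equation}\label{eq: weight}
w\lesssim B\tau^{1/q}.
\end{equation}

\medskip\noindent\emph{Choice of scales.}
Divide $X$ into countably many classes according to the case, the integer $j$ and the submanifold $\Sigma$. The core of the model at a point contains a neighbourhood of that point within its class. By the Lindel\"of property, $X$ is covered by the cores of a sequence of models, indexed by $n=1,2,\dots$.

We choose the parameter $K=K_n$ of the $n$-th model recursively, and write $\Theta^n_b$ and $\Theta^n$ for the resulting cutoffs. In the estimates below for the $n$-th model, the implicit constants depend on $(\bar\gamma,\bar\varrho)$, on the first $n$ models and on $K_1,\dots,K_{n-1}$. They do not depend on $K_n$. Let $A_n\ge9^k$ bound all of them, and take $K_n$ so large that
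\begin{equation}\label{eq: choice}
2^{2qn}A_n\le K_n^{\eta/2}.
\end{equation}

By \eqref{eq: covers} and the compactness of $X$, there is $n_*$ such that $\prod_{n\le n_*}(1-\Theta^n)$ vanishes near $X$. We keep only the first $n_*$ models. After this, we take the neighbourhood of $(\bar\gamma,\bar\varrho)$ small and $K_*$ large, in terms of these finitely many models and parameters.

\medskip\noindent\emph{The children.}
For $n\le n_*$ and each $b$ in the set $\mathfrak B$ of the $n$-th model, define a child by
\[
K_b:=K=K_n,\qquad\phi_b:=\phi\circ\Psi_b,\qquad T_b:=TS_b,\qquad\tau_b:=C_2K^{-j}\tau
\]
and
\[
a_b(\phi(v),T\zeta):=a(\phi(v),T\zeta)\,\Theta^n_b(v,\zeta)\prod_{n'<n}\big(1-\Theta^{n'}(v,\zeta)\big).
\]
Children with $a_b=0$ are omitted. A child is non-stationary if it comes from Case 1 with $j=1$, and stationary otherwise.

Parts a)--c) of Definition~\ref{def: tile} hold by construction and by \eqref{eq: child size}. In Cases 1 and 2, if $\zeta$ lies within distance $K_*^{-1}$ of $T^{-1}Z_b$, then \eqref{eq: pinned} applies to it. By \eqref{eq: child size} and Cauchy's estimates, the function $g$ then satisfies \eqref{eq: jets} with a constant independent of $K$.

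It remains to choose $B_b$. In Cases 2 and 3, put $B_b:=B$. Then \eqref{eq: tile slab} is inherited from the parent. In Case 1, apply Lemma~\ref{lem: sublevel}~a) to $y\mapsto K^jg(b+y/K)$. For $T\zeta\in Z_b$ and $s\ge1$, this and \eqref{eq: weight} give
\[
\nu\{u\in U_b:|\inn{T\zeta}{\Gamma(u)}|\le s\}\lesssim wK^{-k}(K^js/\tau)^{1/q}\lesssim K^{j/q-k}Bs^{1/q}.
\]
So in Case 1 we may put
\begin{equation}\label{eq: new B}
B_b:=C_3K^{j/q-k}B
\end{equation}
with a constant $C_3\ge1$ independent of $K$.

\medskip\noindent\emph{Verification of i)--iii).}
On the support of $a$, the condition $|\inn{T\zeta}{\Gamma(\phi(v))}|\le1$ gives $|\inn{\zeta}{\gamma(v)}|\le K_*^{-1}$. This places $(v,\zeta)$ in the neighbourhood of $X$ where $\prod_{n\le n_*}(1-\Theta^n)$ vanishes. Hence the $a_b$ sum to $a$ there.

By the chain rule, $[a_b]\lesssim[a]$. The remaining assertions in i) and ii) follow from \eqref{eq: choice}, since $\|S_b\|\lesssim1$, the sets $\Psi_b(Q)$ have bounded overlap, and $\#\mathfrak B\le(9K)^k$. The first alternative in iii) holds because $C_2\le K^{1/2}$, $|\det\Psi_b'|\le1$ and $B_b\ge K^{-k}B$.

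\medskip\noindent\emph{Verification of iv).}
Fix $n$, and consider functions whose spectra lie in the sets $Z_b+K_*^{-1}T\mathbb B$ belonging to the $n$-th model. They decouple with a constant
\[
\mathfrak D_n\lesssim K^{\eta/2}(B/B_b)^q.
\]
In Case 1 this follows from Lemma~\ref{lem: decoupling}, the inequality $e(P)\le qk-j$ and \eqref{eq: new B}. In Case 2 it follows from the one-variable case of Lemma~\ref{lem: decoupling}, where $e(P)=0$ because $j>q$. In Case 3 there is only one function.

To insert the weights, fix a non-zero Schwartz function $\varphi$ with spectrum in $\mathbb B$, and set $\varphi_{z'}(z):=\varphi(K_*^{-1}T^\top(z-z'))$. Decoupling and H\"older's inequality give
\begin{align*}
\Big\|\varphi_{z'}\sum_bF_b\Big\|_{2q}^{2q}
&\le\mathfrak D_n\Big(\sum_b\|\varphi_{z'}F_b\|_{2q}^2\Big)^q\\
&\le\mathfrak D_n\Big(\sum_bV_b(z')\Big)^{q-1}\sum_bV_b(z')^{1-q}\|\varphi_{z'}F_b\|_{2q}^{2q}.
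\end{align*}
Divide by $(\sum_bV_b(z'))^{q-1}$ and integrate in $z'$. Any weight $V$ satisfying \eqref{eq: moderate}, in particular a sum of the $V_b$, obeys
\[
\int|\varphi_{z'}(z)|^{2q}V(z')^{1-q}\,dz'\sim K_*^{d+1}|\det T|^{-1}V(z)^{1-q},
\]
with constants depending only on $d$ and $q$. For the children from the $n$-th model, we deduce that
\[
B^{-q}\mathcal B\Big(\sum_bF_b,\sum_bV_b\Big)\lesssim K^{\eta/2}\sum_bB_b^{-q}\mathcal B(F_b,V_b).
\]
To combine the models, use $|\sum_nx_n|^{2q}\le\sum_n2^{2qn}|x_n|^{2q}$, the fact that $\mathcal B(F,V)$ decreases in $V$, and \eqref{eq: choice}.

\medskip\noindent\emph{Verification of v).}
For a non-stationary child, \eqref{eq: pinned} gives $|\partial_1\inn{\zeta}{\gamma\circ\Psi_b}|\gtrsim K^{-1}$ on $Q$. This suffices once $K_*$ is large.

For the stationary children, fix $\xi$ and $n$. By \eqref{eq: choice}, it is enough to show that the children from the $n$-th model satisfy
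\[
\sum_{b:\ \xi\in\pi Z_b}B_b\lesssim B.
\]
This is clear in Case 3. In the other cases $j\ge2$. Since the last coordinate of $\Gamma$ is constant, $\nabla^{j-1}g$ depends on $T\zeta$ only through $\xi=\pi T\zeta$. By \eqref{eq: jets}, all the points $b$ in the sum therefore satisfy $|\nabla^{j-1}g(b)|\lesssim K^{-1}$ for one and the same function $g$ as in \eqref{eq: pinned}.

In Case 2 there are $O(1)$ such points, since $|g^{(j)}|\gtrsim1$. In Case 1 there are $O(K^{k-j/q})$ of them by Lemma~\ref{lem: sublevel}~b), and \eqref{eq: new B} gives the required bound. This proves Proposition~\ref{prop: step}, and with it the positive part of Theorem~\ref{thm: main}. \qed

\section{Sharpness of Theorem~\ref{thm: main}}\label{sec: sharpness}

\subsection{Necessity of $p\ge h(\mu)$}
This is the usual test on slabs; compare \cite{IS}. Suppose that $\cM$ is bounded on $L^p$. Fix $\xi\ne0$ and $\delta>0$, and let $L$ be large. Take a continuous function $0\le f\le1$ which equals one on
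\[
\{x:|\inn{\xi}{x}|\le2\delta,\ |x|\le2L\}
\]
and is supported in the double of this set. If $|x|\le L$ and $t:=\inn{\xi}{x}\in[1,2]$, then $\inn{\xi}{x-ty}=t(1-\inn{\xi}{y})$. Consequently,
\[
\cM f(x)\ge\mu\{y:|\inn{\xi}{y}-1|\le\delta\}.
\]
Such points $x$ fill a set of measure $\sim L^{d-1}/|\xi|$, while $\|f\|_p^p\lesssim\delta L^{d-1}/|\xi|$. Thus \eqref{eq: slab} holds with $q=p$, uniformly in $\xi$. Hence $p\ge h(\mu)$, which completes the proof of Theorem~\ref{thm: main}.

\subsection{The range of exponents}
For an integer $q\ge2$, consider a smooth measure on the hypersurface $y_d=1+y_1^q$ whose density is positive at $(0,\dots,0,1)$. It satisfies \eqref{eq: decay} by van der Corput's lemma, and $h(\mu)\ge q$. So the exponent in Theorem~\ref{thm: decay} cannot be lowered.

For $p<2$ there are obstructions other than slabs. The unit sphere in $\R^3$ has $h(\mu)=1$, but its maximal function is unbounded for $p\le3/2$ \cite{Stein76}.

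\section{Further extensions}\label{sec: further}

Suppose that $\mu\ne0$ and that $\Phi$ is real analytic on a connected neighbourhood of the support of $\rho$. Then the decay hypothesis in Theorem~\ref{thm: main} is unnecessary. By Fubini's theorem, we may replace $\R^d$ with the linear span of the image of this neighbourhood, the case $\Phi\equiv0$ being trivial. If the image now lies in an affine hyperplane, that hyperplane misses the origin and $h(\mu)=\infty$. Otherwise $\inn{\xi}{\Phi}$ is non-constant for every $\xi\ne0$, so $\Phi$ has finite type and $\widehat\mu$ has power decay.

When $k=1$, Lemma~\ref{lem: rank one} holds for every $d$, because every form in one variable is a pure power. For smooth curves satisfying the decay hypothesis, the proof therefore gives boundedness for $p>\max\{2,h(\mu)\}$ in all dimensions.

For $k\ge2$ and $d\ge6$, that lemma can fail when $q<\lfloor d/2\rfloor$. For instance, take $q=2$, $\Sigma=\R^2$ and
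\[
\gamma(v)=(v_1,v_1^2,v_1^3,v_2,v_2^2,v_2^3,1).
\]
The form $v_1^3$ is not mild, and $E_3$ has rank two. This is not a counterexample to the conjecture, but it shows that further local models are needed in \S\ref{subsec: models}. We leave open whether the term $\lfloor d/2\rfloor$ can be removed from Theorem~\ref{thm: main}.

\end{document}
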